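\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\done}{$\diamond$ \medskip}

\begin{document}

\title[The remainder in Yoccoz's theorem]{H\"older continuity of the remainder in Yoccoz's theorem on the size of Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $R(\alpha)$ be the smallest conformal radius of a Siegel disk among all univalent maps of the unit disk fixing the origin with multiplier $e^{2\pi i\alpha}$, and let $\Phi$ be the Brjuno function. Yoccoz (Ast\'erisque {\bf 231}, 1995) proved that $\log R+\Phi$ is bounded. We prove that it extends to a H\"older continuous function $\Upsilon$ on the whole of $\R/\Z$. At rational numbers $\Upsilon$ is given by a coefficient problem for univalent functions. At every irrational number, Brjuno or not, it determines the asymptotic size of the smallest domain which is stable for a long finite time. The proof is based on the Faber polynomials of the linearization and on the Riemann maps of nested stability domains. It uses no renormalization, and gives both of Yoccoz's inequalities along the way.

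\smallskip

\begin{center}
{\em AMS Subject Classification: 37F50, 30C50}
\end{center}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\SSS$ be the class of univalent functions $F$ on the unit disk $\D$ with $F(0)=0$, $F'(0)=1$, and let $\lambda=e^{2\pi i\alpha}$ with $\alpha$ irrational. For $f=\lambda F$ there is a unique formal series $h(w)=w+h_2w^2+\dots$ with $f(h(w))=h(\lambda w)$, the {\it linearization} of $f$. The conformal radius $r(f)$ of the Siegel disk of $f$ is the largest $r\geq0$ such that $h$ converges for $|w|<r$ and takes values in $\D$ there. Put
$$
R(\alpha)=\inf_{F\in\SSS}r(\lambda F).
$$
Following the work of Siegel (\cite{siegel}) and Brjuno (\cite{brjuno}), Yoccoz (\cite{yoccoz}) proved that $R(\alpha)>0$ exactly when the {\it Brjuno function} $\Phi(\alpha)$ (see section 2) is finite, and that in this case
\begin{equation}\label{yoc}
|\log R(\alpha)+\Phi(\alpha)|\leq C
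\end{equation}
for a universal constant $C$. The lower bound for $R$ also has a proof by majorant series (Davie \cite{davie}, Carletti and Marmi \cite{cm}).

\medskip

Both terms in (\ref{yoc}) are unbounded on every interval, and one may ask how exactly their singularities cancel. For the quadratic polynomial $\lambda z+z^2$, Marmi, Moussa and Yoccoz (\cite{mmy}) conjectured that the analogous remainder is H\"older continuous with exponent $1/2$. Behaviour of this kind is expected of the critical functions of one-dimensional holomorphic small divisor problems in general (\cite{mm}). Buff and Ch\'eritat (\cite{bc}) proved that the quadratic remainder is continuous, and Cheraghi and Ch\'eritat (\cite{cc}) proved the conjecture on the Cantor set of rotation numbers of high type. These proofs depend on the global dynamics of the polynomial, or on its critical point. For Yoccoz's function $R$ itself, to our knowledge nothing beyond (\ref{yoc}) has been proved, and even the continuity of the remainder was unknown.

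\medskip

\noindent{\bf Notation:} We write $\D_r=\{|z|<r\}$, and $[w^k]g$ for the coefficient of $w^k$ in $g$. Fractions $p/q$ are reduced, with $q\geq1$, and $\Delta(q)=\log(2q)/q$. The letters $C$ and $c$ stand for large and small positive absolute constants, which may change from line to line. The Koebe theorems and Littlewood's bound $|[z^j]F|\leq ej$ for $F\in\SSS$ are used freely (see \cite{pomm}).

\medskip

Our main result holds with no restriction on the rotation number:

\begin{theorem}\label{holder} (H\"older continuity of the remainder). There are $\theta>0$ and a $\theta$-H\"older continuous function $\Upsilon:\R/\Z\to\R$ such that for every irrational $\alpha$
$$
R(\alpha)=\exp\big(\Upsilon(\alpha)-\Phi(\alpha)\big).
$$
\end{theorem}

If $f$ has multiplier $e^{2\pi ip/q}$, then $f^q(z)=z+A(f)z^{q+1}+O(z^{q+2})$. Let $M(p/q)$ be the maximum of $|A(e^{2\pi ip/q}F)|$ over $F\in\SSS$, and let $\Phi_{\rm trunc}(p/q)$ be the finite Brjuno sum of $p/q$.

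\begin{theorem}\label{rational} (Values at rational numbers). For every $p/q$,
$$
\Upsilon(p/q)=\Phi_{\rm trunc}(p/q)+\frac1q\log\frac{2\pi}{qM(p/q)}.
$$
In particular $\Upsilon(0)=\log\pi$ and $\Upsilon(1/2)=\frac12\log2\pi$.
\end{theorem}

For example, $R(\alpha)\sim\pi\alpha\,e^{-\alpha\Phi(1/\alpha)}$ as $\alpha$ decreases to $0$ through Brjuno numbers.

\medskip

At non-Brjuno numbers $R$ vanishes, but $\Upsilon$ still has a dynamical meaning. Let $U_T(f)$ be the component containing $0$ of the set of $z\in\D$ whose first $T$ iterates lie in $\D$. Let $\rho_T(f)$ be its conformal radius at $0$, and put $R_T(\alpha)=\inf_F\rho_T(\lambda F)$. Lower bounds for such stability domains are known (see \cite{carletti} and the references there). We obtain an asymptotic formula. In it, $q_n$ are the denominators of the convergents of $\alpha$, and $\Phi_n$ is the sum of the first $n$ terms of $\Phi$.

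\begin{theorem}\label{time} (Stability for a finite time). Let $\alpha$ be irrational, and define $n=n(T)$ by $q_n\leq T<q_{n+1}$. Then as $T\to\infty$,
$$
R_T(\alpha)\sim T^{-1/q_n}\exp\big(\Upsilon(\alpha)-\Phi_n(\alpha)\big).
$$
\end{theorem}

The exponent $\theta$ given by our proof is small. We do not reach the exponent $1/2$, and we make no claim about the conjecture for the quadratic polynomial. At almost every point, however, we can say more. Call $\gamma\in(0,1]$ {\it admissible} if
$$
\int_0^{2\pi}\frac{dt}{|F'(re^{it})|}\leq C_\gamma(1-r)^{-\gamma}\qquad(F\in\SSS,\ 0<r<1).
$$
By Koebe's theorem $\gamma=1$ is admissible, and by the recent preprint \cite{oai} so is some $\gamma<1/4$. With the latter value the next theorem gives the exponent $4/9$. Recall that $\alpha$ is of {\it Roth type} if $q_{n+1}=O(q_n^{1+\ep})$ for all $\ep>0$, and that almost every number is of Roth type.

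\begin{theorem}\label{roth} (Exponent at numbers of Roth type). Let $\gamma$ be admissible, $\alpha$ of Roth type and $0<s<1/(2+\gamma)$. Then $|\Upsilon(\alpha')-\Upsilon(\alpha)|=O(|\alpha'-\alpha|^s)$ as $\alpha'\to\alpha$.
\end{theorem}

The proofs compare $\rho_T(f)$ with the size of the Faber polynomials of $h$. A Faber polynomial is almost invariant under $f$, so if it is small then $U_T$ is large (section 4). Conversely, if two consecutive domains $U_t$, $U_{t+1}$ have almost the same conformal radius, then $f$ is close to a rotation in the Riemann coordinate, and this bounds the Faber polynomials (section 3). The use of Riemann maps of non-escaping sets goes back to Perez-Marco (\cite{pm}), and Biswas (\cite{biswas}) studied the transition maps of the resulting Loewner chain. Our chain is discrete and is indexed by the escape time. To see that the worst case occurs we use a quadratic differential with invariant polar part (section 5), an object familiar from Epstein's work (\cite{epstein}). The comparison of successive convergents with errors $O(\Delta(q_n))$, the form of Theorem \ref{rational} and the model of section 6 all have counterparts for quadratic polynomials in \cite{bc}.

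\medskip

Theorems \ref{holder}--\ref{time} are proved in section 7 and Theorem \ref{roth} in section 8.

\section{The Brjuno function}

For $\alpha$ irrational let $\alpha_0=\{\alpha\}$, $\alpha_{n+1}=\{1/\alpha_n\}$, $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. Then
$$
\Phi_n(\alpha)=\sum_{j=0}^{n-1}\beta_{j-1}\log\frac1{\alpha_j},\qquad\Phi(\alpha)=\lim_{n\to\infty}\Phi_n(\alpha)\in(0,+\infty].
$$
(The variant of $\Phi$ defined by nearest-integer continued fractions differs from this one by a $1/2$-H\"older function, \cite[Theorem 4.6]{mmy}, so Theorem \ref{holder} holds for both.)

The convergents $p_n/q_n$ satisfy $\beta_n=|q_n\alpha-p_n|=1/(q_{n+1}+q_n\alpha_{n+1})$. Hence $\log(1/\alpha_n)=\log q_{n+1}+O(\log2q_n)$ and $0\leq1/q_n-\beta_{n-1}\leq\alpha_n/q_n$, which gives
\begin{equation}\label{term}
\Phi_{n+1}(\alpha)-\Phi_n(\alpha)=\frac{\log q_{n+1}}{q_n}+O(\Delta(q_n)).
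\end{equation}
Since $q_{j+2}\geq2q_j$, we have $\sum_{j\geq n}\Delta(q_j)\leq C\Delta(q_n)$. The points $j\alpha\in\R/\Z$, $0\leq j<q_n$, are at distance at least $1/(2q_n)$ from one another, so
\begin{equation}\label{div}
|\lambda^j-\lambda|\geq\frac1{q_n}\quad(2\leq j\leq q_n),\qquad\sum_{j=2}^{q_n}\frac1{|\lambda^j-\lambda|}\leq Cq_n\log2q_n.
\end{equation}

Let $I_n(\alpha)$ be the closed interval with endpoints $p_n/q_n$ and $(p_n+p_{n-1})/(q_n+q_{n-1})$. Its irrational points have the same convergents as $\alpha$ up to order $n$. For $j<n$ the function $\beta_j$ is affine on $I_n(\alpha)$, with slope $\pm q_j$, and is at least $1/(2q_{j+1})$. So $\Phi_n$ extends smoothly to this interval, and differentiating term by term gives
\begin{equation}\label{lip}
|\Phi_n'|\leq Cq_n\log2q_n\quad\hbox{on }I_n(\alpha).
\end{equation}
We define $\Phi_{\rm trunc}(p_n/q_n)$ as the value of this extension at $p_n/q_n$. The two continued fraction expansions of a rational number give the same value, since the extra term in the longer one is a multiple of $\log1$.

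\section{Stability domains}

Let $f=\lambda F$ with $F\in\SSS$ and $|\lambda|=1$; here $\lambda$ may be a root of unity. The domains $U_T=U_T(f)$ are simply connected by the maximum principle, and $U_{T+1}\cup f(U_{T+1})\subset U_T$. Let $\phi_T:\D\to U_T$ be the Riemann map with $\phi_T(0)=0$, $\phi_T'(0)=\rho_T$. The two transition maps
$$
\omega_0=\phi_T^{-1}\circ\phi_{T+1},\qquad\omega_1=\phi_T^{-1}\circ f\circ\phi_{T+1}
$$
are univalent self-maps of $\D$, with derivatives $a$ and $\lambda a$ at $0$, where $a=\rho_{T+1}/\rho_T$. We have $a\geq1/16$, because $U_T\supset\D_{\rho_T/4}$ and $|f(z)|\leq4|z|$ for $|z|\leq1/2$.

If $\alpha$ is irrational then $\rho_T$ decreases to $r(f)$. Indeed $h(\D_{r(f)})\subset U_T$, so $r(f)\leq\rho_T$ by the Schwarz Lemma. Conversely, if $\lim\rho_T>0$ then $\omega_0$ and $\omega_1$ tend to the identity and to the rotation, and any limit $\phi$ of the maps $\phi_T$ satisfies $f(\phi(w))=\phi(\lambda w)$.

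The next lemma is a quantitative form of this argument, which also allows the multiplier to vary.

\begin{lemma}\label{chart} For each $T\geq1$ there is a univalent map $\phi:\D\to\D$ with $\phi(0)=0$, $\phi'(0)=\rho_T$ and the following property. Let $0<y\leq1$ and $\mu\in\C$ satisfy $1/T+|\mu-1|\leq cy^2$. Then $g=\phi^{-1}\circ(\mu f)\circ\phi$ is defined on $\D_{e^{-y}}$, and
$$
|g(w)-\mu\lambda w|\leq\frac Cy\left(\frac1T+|\mu-1|\right)|w|.
$$
\end{lemma}

\pf Choose $t$ with $0\leq t<T$ and $1/\rho_{t+1}-1/\rho_t\leq1/(T\rho_T)$. With $a=\rho_{t+1}/\rho_t$ and $s=\rho_T/\rho_{t+1}\leq1$ this reads $(1-a)s\leq1/T$. Put $\phi(w)=\phi_{t+1}(sw)$ and $\tilde\omega_i(w)=\omega_i(sw)/(as)$, where $\omega_0,\omega_1$ are the transition maps at time $t$. The Schwarz--Pick Lemma for $\omega_i(w)/w$ gives
$$
|\tilde\omega_i(w)-\lambda^iw|\leq\frac{2(1-a)s|w|^2}{a(1-|w|)}\leq\frac{32|w|}{T(1-|w|)}\qquad(i=0,1).
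$$
By Rouch\'e's Theorem, for $|w|<e^{-y}$ the equation $\tilde\omega_0(x)=\tilde\omega_1(w)$ has a solution $x=g_0(w)$ with $|x-\lambda w|\leq C|w|/(Ty)$. Then $\phi\circ g_0=f\circ\phi$, which settles the case $\mu=1$.

In general, the map $x\mapsto\phi^{-1}(\mu\phi(x))$ is the time one map of the vector field $(\log\mu)\,\phi/\phi'$. Since $|\phi(x)/\phi'(x)|\leq2|x|/(1-|x|)$, it is defined for $|x|\leq e^{-y/2}$ and moves $x$ by at most $C|\mu-1||x|/y$. We compose it with $g_0$. \done

If a germ $g$ has multiplier $\lambda\in\C^*$ and $\lambda^j\neq\lambda$ for $2\leq j\leq k$, there is a unique polynomial $H(w)=w+\dots+H_kw^k$ with $g(H(w))=H(\lambda w)+O(w^{k+1})$. We call it the {\it $k$-jet of the linearization}. Writing $g(w)=\lambda w+G(w)$, we have
\begin{equation}\label{rec}
(\lambda^j-\lambda)H_j=[w^j]\,G\circ H\qquad(2\leq j\leq k),
\end{equation}
and the right side involves only $H_2,\dots,H_{j-1}$.

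\begin{lemma}\label{major} Let $0<y\leq1$, and let $G(w)=O(w^2)$ satisfy $|G(w)|\leq\delta|w|$ on $\D_{e^{-y}}$. Suppose that $|\lambda^j-\lambda|\geq1/X$ for $2\leq j\leq k$, and that $2X\delta\leq y^2$. Then $|H(w)-w|\leq2X\delta|w|/y\leq y|w|$ on $\D_{e^{-3y}}$.
\end{lemma}

\pf By Cauchy's estimates, $\hat G(x)=\sum|G_j|x^j\leq\delta x/y$ for $0\leq x\leq e^{-2y}$. Fix $x\leq e^{-3y}$, and put $S_j=\sum_{i\leq j}|H_i|x^i$ and $\eta=X\delta/y\leq y/2$. By (\ref{rec}), $S_j\leq x+X\hat G(S_{j-1})$. If $S_{j-1}\leq(1+2\eta)x$ then $S_{j-1}\leq e^{-2y}$, so $S_j\leq x+\eta(1+2\eta)x\leq(1+2\eta)x$. We conclude by induction. \done

\section{Faber polynomials of the linearization}

Let $f=\lambda F$ with $F\in\SSS$ and $\lambda\in\C^*$, and suppose that the $k$-jet $h$ of its linearization exists. The functional $\Lambda_k(\varphi)=[w^k]\,\varphi\circ h$ on germs at $0$ satisfies $\Lambda_k(\varphi\circ f)=\lambda^k\Lambda_k(\varphi)$. Put
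$$
N_k(f)=\max_{1\leq j\leq k}|\Lambda_k(z^j)|\geq1,\qquad u_k(f)=\frac1k\log N_k(f).
$$
For real $\alpha$ let $u_k(\alpha)=\max_{F\in\SSS}u_k(e^{2\pi i\alpha}F)$. Note that $u_1=0$. By Cauchy's estimates,
\begin{equation}\label{cauchy}
\hbox{if }\psi:\D_\rho\to\D\hbox{ is holomorphic and }\psi=h+O(w^{k+1}),\hbox{ then }u_k(f)\leq-\log\rho.
\end{equation}

\begin{lemma}\label{faber} If $|\lambda|=1$, then $\rho_T(f)^{-k}\leq Ck^2TN_k(f)$ for all $T\geq1$.
\end{lemma}

\pf Write $N=N_k(f)$. The $k$-th Faber polynomial of $h$ is the polar part $P$ of $(h^{-1})^{-k}$ at $0$. Substituting $z=h(w)$ in the residues which give its coefficients, we find
$$
P(z)=\sum_{j=1}^k\frac kj\Lambda_k(x^j)z^{-j}=-k\Lambda_k\big(\log(1-x/z)\big),
$$
where $\Lambda_k$ acts in the variable $x$. The leading term is $z^{-k}$, and $|P(z)|\leq k^2N$ for $|z|\geq1$.

Suppose that $z\notin f(\D)$. Then $\varphi(x)=\log(1-f(x)/z)$ is holomorphic in $\D$, and $|\varphi'(x)|\leq4/(1-|x|)$ by the one-quarter theorem. So the Taylor coefficients of $\varphi$ are at most $4e$ in modulus, and $|P(z)|=k|\Lambda_k(\varphi)|\leq11k^2N$.

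Since $h^{-1}\circ f=\lambda h^{-1}(1+O(z^k))$, the function $E=P\circ f-\lambda^{-k}P$ is holomorphic at $0$, and hence in $\D$. As $|z|\to1$, the point $f(z)$ accumulates only outside $f(\D)$. The maximum principle gives $|E|\leq12k^2N$ in $\D$.

Let $L=12k^2N(T+1)$. If $|P(z)|>L$, then by induction $|P(f^i(z))|>12k^2N$ and $f^i(z)\in\D$ for $0\leq i\leq T$. Such a point is not on $\partial U_T$, so $|P|\leq L$ on $\partial U_T$. The function $w^kP(\phi_T(w))$ is holomorphic in $\D$ and takes the value $\rho_T^{-k}$ at $0$. Hence $\rho_T^{-k}\leq L$. \done

Together with the lemmas of section 3 this yields our basic inequality.

\begin{prop}\label{compare} Let $F\in\SSS$, $|\lambda|=1$, $X\geq1$, and let $k,l\geq1$ be integers. Suppose that $\lambda'\in\C$ satisfies $|\lambda'-\lambda|\leq c/(l^3X)$ and $|\lambda'^j-\lambda'|\geq1/X$ for $2\leq j\leq k$. Then
\begin{equation}\label{comp1}
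u_k(\lambda'F)\leq-\log\rho_T(\lambda F)+3/l\qquad\hbox{for }T\geq Cl^3X.
\end{equation}
If $u_l(\lambda F)$ is defined, then
\begin{equation}\label{comp2}
u_k(\lambda'F)\leq u_l(\lambda F)+\frac{\log X}l+C\Delta(l).
\end{equation}
\end{prop}

\pf Apply Lemma \ref{chart} to $\lambda F$ with $y=1/l$ and $\mu=\lambda'/\lambda$. The resulting map $g$ satisfies the hypotheses of Lemma \ref{major}, so the $k$-jet $H$ of its linearization maps $\D_{e^{-3/l}}$ into $\D_{e^{-2/l}}$. The function $\psi(w)=\phi(H(w/\rho_T))$ agrees to order $k$ with the linearization of $\lambda'F$, and (\ref{cauchy}) gives (\ref{comp1}). For (\ref{comp2}), take $T=\lceil Cl^3X\rceil$ and use Lemma \ref{faber} with $l$ in place of $k$. \done

\begin{cor}\label{limit} If $\alpha$ is irrational, then $-\log r(f)=\sup_ku_k(f)$ for $f=\lambda F$, and $-\log R(\alpha)=\lim_{k\to\infty}u_k(\alpha)$.
\end{cor}

\pf By (\ref{cauchy}), $u_k(f)\leq-\log r(f)$, and so $u_k(\alpha)\leq-\log R(\alpha)$. By Lemma \ref{faber}, $-\log\rho_T(f)\leq\liminf_ku_k(f)\leq\liminf_ku_k(\alpha)$ for every $T$ and $f$. Let $T\to\infty$. \done

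\section{The resonant coefficient}

In this section and the next we fix $p/q$, put $\lambda_0=e^{2\pi ip/q}$, and write $A\lesssim B$ for $A\leq(2q)^CB$. If $\lambda\in\C$ and $|\lambda-\lambda_0|\leq cq^{-4}$, then $|\lambda^j-1|\geq1/q$ for $0<j<2q$, $j\neq q$. So a germ $f$ with multiplier $\lambda$ has a $q$-jet of linearization $h$. Its {\it resonant coefficient} $a(f)$ is defined by
$$
f(h(w))-h(\lambda w)=\lambda\,a(f)\,w^{q+1}+O(w^{q+2}).
$$
The number $a(\lambda F)$ is holomorphic in $\lambda$. If $\lambda^q\neq1$, the next coefficient of the linearization is $h_{q+1}=a(f)/(\lambda^q-1)$. If $\lambda=\lambda_0$, then $A(f)=qa(f)$. Put
$$
m=\max_{F\in\SSS}|a(\lambda_0F)|=M(p/q)/q,\qquad N=\max_{F\in\SSS}N_q(\lambda_0F).
$$

\begin{lemma}\label{res} Let $\lambda,\lambda'$ be within $cq^{-4}$ of $\lambda_0$, with $|\lambda|=1$, and let $T\geq Cq^4$. Then
$$
|a(\lambda'F)|\leq Cq^2\left(\frac1T+|\lambda'-\lambda|+|\lambda'^q-1|\right)\rho_T(\lambda F)^{-q}.
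$$
In particular $|a(\lambda'F)|\lesssim N$.
\end{lemma}

\pf Take $\phi,g,H$ as in the proof of Proposition \ref{compare}, with $k=l=X=q$. Let $\psi=\phi\circ H$ and $b=[w^{q+1}]\psi$. Then $\psi(w)=h(\rho_Tw)+bw^{q+1}+\dots$, where $h$ is the $q$-jet for $\lambda'F$. Computing the coefficient of $w^{q+1}$ in $\lambda'F(\psi(w))-\psi(\lambda'w)=\phi(g(H(w)))-\phi(H(\lambda'w))$ gives
$$
\rho_T^{q+1}a(\lambda'F)=\rho_T\,a(g)+(\lambda'^q-1)b.
$$
On $\D_{e^{-3/q}}$ we have $|\psi|\leq Cq^2\rho_T$ and $|G\circ H|\leq Cq(1/T+|\lambda'-\lambda|)$, where $G=g-\lambda'w$. Since $\lambda'a(g)=[w^{q+1}]G\circ H$, Cauchy's estimates give the first claim. For the second take $\lambda=\lambda_0$, $T=\lceil Cq^4\rceil$, and use Lemma \ref{faber}. \done

The converse inequality says that if one map in the class has a large Faber polynomial, then some map in the class has a large resonant coefficient.

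\begin{prop}\label{strong} $N\lesssim m$.
\end{prop}

\pf Fix $f=\lambda_0F$, with $q$-jet $h$, and let $s=q/(q+1)$. For a germ of vector field $v=O(z^2)$, write $f^*v=(v\circ f)/f'$ and
$$
\Theta(v)=[w^{q+1}]\,h^*v.
$$
The germ $g=h^{-1}\circ f\circ h$ is $\lambda_0w+O(w^{q+1})$. So for $\tilde v=h^*v$ we have $(g^i)^*\tilde v=\lambda_0^{-i}\tilde v(\lambda_0^iw)+O(w^{q+2})$. This has two consequences. First, $\Theta(f^*v)=\Theta(v)$. Second, if $f_b(z)=f(z+bv(z))$, then
$$
\frac{d}{db}\Big|_{b=0}h^{-1}\circ f_b^q\circ h=(g^q)'\sum_{i=0}^{q-1}(g^i)^*\tilde v=q\,\Theta(v)w^{q+1}+O(w^{q+2}),
$$
so that $\Theta(v)$ is the derivative of $a(f_b)$ at $b=0$.

Take $v=z^j$ with $2\leq j\leq q+1$, and $|b|\leq1/(q+1)$. Then $f_b$ is univalent on $\D_s$. The map $f_b(sz)/s$ lies in $\lambda_0\SSS$ and has resonant coefficient $s^qa(f_b)$, so $|a(f_b)|\leq em$. By Cauchy's estimate in $b$,
\begin{equation}\label{theta}
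|\Theta(z^j)|\lesssim m\qquad(2\leq j\leq q+1).
\end{equation}

Now consider the quadratic differential $Q(z)dz^2$, where
$$
Q(z)=\sum_{j=2}^{q+1}\Theta(x^j)z^{-j-1}=z^{-2}\,\Theta\left(\frac{x^2}{z-x}\right)
$$
and $\Theta$ acts in the variable $x$. Its leading term is $z^{-q-2}$, and (\ref{theta}) gives
\begin{equation}\label{Q}
|z^2Q(z)|\lesssim m|z|^{-q}\qquad(|z|\leq1).
\end{equation}
We have $\Theta(v)=\Res_0(Qv)$ for all $v=O(z^2)$. By the invariance of $\Theta$, the difference $E=(Q\circ f)f'^2-Q$ therefore has at most a double pole at $0$. We claim that
\begin{equation}\label{E}
|z^2E(z)|\lesssim m\qquad(|z|\leq s).
\end{equation}
By the maximum principle we may assume $|z|=s$. Put $\zeta=f(z)$. By the invariance again, $\zeta^2Q(\zeta)=\Theta(v)$ with
$$
v(x)=\frac{f(x)^2}{(\zeta-f(x))f'(x)}.
$$
This function is holomorphic in $\D_s$. On $|x|=s^2$ we have $|f/f'|\leq Cq$, and $|\zeta-f(x)|\geq(s-s^2)|f'(x)|/4$ by the one-quarter theorem. So the coefficients of $v$ up to order $q+1$ are $\lesssim1$, and $|\zeta^2Q(\zeta)|\lesssim m$. Since $|zf'(z)/f(z)|\leq Cq$, this and (\ref{Q}) prove (\ref{E}).

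Let $T=\lceil Cq^4\rceil$, so that $N_q(f)\leq e^3\rho_T^{-q}$ by (\ref{comp1}). It remains to show that $\rho_T^{-q}\lesssim m$. On $U_T$ define
$$
\Psi=\sum_{i=0}^T|f^i/s|^{2q},\qquad\sigma=\left(\sum_{i=0}^T\left|\frac{(f^i)'}{f^i}\right|^2\right)^{1/2}.
$$
For a regular value $\tau\in(1/2,1)$ of $\Psi$, let $\Omega_\tau$ be the component of $\{\Psi<\tau\}$ containing $0$. All the iterates $f^i$, $i\leq T$, map $\Omega_\tau$ into $\D_s$, so $\Omega_\tau$ is relatively compact in $U_T$. Since $\Psi$ is subharmonic, $\Omega_\tau$ is a smooth Jordan domain. At each point of $\partial\Omega_\tau$ there is an $i\leq T$ with $|f^i/s|^{2q}\geq1/(2T+2)$, and so with $|f^i|^{-q}\lesssim1$. From
$$
Q=(Q\circ f^i)\,((f^i)')^2-\sum_{j<i}(E\circ f^j)\,((f^j)')^2
$$
and (\ref{Q}), (\ref{E}) we get $|Q|\lesssim m\sigma^2$ on $\partial\Omega_\tau$.

If $\chi:\D\to\Omega_\tau$ is the Riemann map fixing $0$, then $w^{q+2}Q(\chi(w))\chi'(w)^2$ is holomorphic, with value $\chi'(0)^{-q}$ at $0$. The square root of its modulus is subharmonic, and $|\chi'(0)|\leq\rho_T$. Hence
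$$
2\pi\rho_T^{-q/2}\leq\int_{\partial\Omega_\tau}|Q|^{1/2}|dz|\lesssim m^{1/2}\int_{\partial\Omega_\tau}\sigma|dz|.
$$

Finally we choose $\tau$ so that the last integral is $\lesssim1$. Let $Z=\{1/2\leq\Psi<1\}$. Since $|\nabla\Psi|\leq2q\sigma\Psi$ and the maps $f^i$ are injective, the coarea formula gives
$$
\int_{1/2}^1\int_{\partial\Omega_\tau}\sigma|dz|\,d\tau\leq2q\int_Z\sigma^2dA=2q\sum_{i=0}^T\int_{f^i(Z)}\frac{dA}{|z|^2}.
$$
We have $|f(z)|\geq|z|/4$ in $\D$ and $|f(z)|\leq4|z|$ in $\D_{1/2}$. So if one of the points $f^i(z)$, $i\leq T$, has modulus less than $e^{-CT}$, then all of them are small and $\Psi(z)<1/2$. Thus $f^i(Z)\subset\{e^{-CT}\leq|z|<1\}$, and the right side is at most $CqT^2\lesssim1$. \done

In particular $m>0$. By Lemma \ref{res}, Proposition \ref{strong} and the Schwarz Lemma in the variable $\lambda$,
\begin{equation}\label{alip}
|a(\lambda F)-a(\lambda_0F)|\lesssim m|\lambda-\lambda_0|\qquad(|\lambda-\lambda_0|\leq cq^{-4}).
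\end{equation}
By Proposition \ref{strong} and (\ref{comp2}) with $k=l=X=q$,
\begin{equation}\label{mlow}
N_q(\lambda F)\lesssim N\lesssim m\qquad(|\lambda-\lambda_0|\leq cq^{-4}).
\end{equation}
Also (\ref{comp2}) with $l=1$ gives $\frac1q\log N\leq\log q+C$, and $m\lesssim N$, so
\begin{equation}\label{mup}
\frac1q\log m\leq C\log2q.
\end{equation}

\section{Rotation numbers near a rational number}

Errors of size $\Delta(q)$ are too large to give continuity at $p/q$, and we need a sharper estimate there. Let $\alpha=p/q+\ep$ be irrational and $\lambda=e^{2\pi i\alpha}$, and suppose that $|\ep|\leq(2q)^{-K}$ for a large absolute constant $K$. Then $p/q$ is a convergent of $\alpha$. The next denominator $q'$ satisfies $1/(2q')<q|\ep|<1/q'$.

\begin{lemma}\label{normal} There is $t>0$ with $t^{-q}\lesssim m$ and the following property. For each $f=\lambda F$, $F\in\SSS$, there is a univalent map $\chi:\D\to\D$ with $\chi(0)=0$, $\chi'(0)=t$, such that the germ $g=\chi^{-1}\circ f\circ\chi$ extends holomorphically to $\D$ and satisfies
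$$
g(\zeta)=\lambda\zeta(1+\xi(\zeta)),\qquad\xi(\zeta)=a(g)\zeta^q+O(\zeta^{2q}),\qquad|\xi|\leq1/(2q).
$$
\end{lemma}

\pf Say that $g$ has {\it defect} $\delta$ on a disk if $|g(\zeta)-\lambda\zeta|\leq\delta|\zeta|$ there. Suppose that $g$ has defect $\delta$ on $\D_r$, that $|H(\zeta)-\zeta|\leq\eta|\zeta|$ on $\D_r$, and that $\delta,\eta\leq c/q$. By Cauchy's estimates and Rouch\'e's Theorem, $H$ is then univalent on $\D_{re^{-1/q}}$, and $H^{-1}\circ g\circ H$ has defect $C(\delta+\eta)$ on $\D_{re^{-3/q}}$.

Let $T=(2q)^{C_0}$, with $C_0$ a large integer. Lemma \ref{chart} gives a conjugate $\phi^{-1}\circ f\circ\phi$ with defect $\lesssim1/T$ on $\D_{e^{-1/q}}$. We conjugate it by the $q$-jet $H^{(1)}$ of its linearization. By Lemma \ref{major} the result, of the form $\lambda\zeta(1+\sum_{j\geq q}\xi_j\zeta^j)$, has defect $\lesssim1/T$ on $\D_{e^{-6/q}}$. A further conjugation by
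$$
H^{(2)}(\zeta)=\zeta+\sum_{q<j<2q}\frac{\xi_j}{\lambda^j-1}\,\zeta^{j+1}
$$
removes the terms with $q<j<2q$, and leaves a defect $\lesssim1/T$ on $\D_{e^{-9/q}}$. The exponents implicit in these bounds do not depend on $C_0$, so we can fix $C_0$ so that all of them are at most $c/q$.

Put $t=e^{-9/q}R_T(\alpha)$ and $\chi(\zeta)=\phi\circ H^{(1)}\circ H^{(2)}(t\zeta/\rho_T(f))$. Lemma \ref{faber} and (\ref{mlow}) give $t^{-q}\lesssim m$. \done

\begin{prop}\label{near} There are absolute constants $K$ and $\theta_0>0$ such that for $|\ep|\leq(2q)^{-K}$,
$$
u_{q'}(\alpha)=\frac1q\log\frac m{2\pi|\ep|}+O(|\ep|^{\theta_0}).
$$
\end{prop}

\pf Let $\theta_1>0$ be a small absolute constant, and take $K\geq1/\theta_1$. Choose $k=\nu q+1$, with $\nu\geq1$ an integer, such that $|\ep|^{-\theta_1}\leq k\leq2|\ep|^{-\theta_1}$. Then $2q\leq k\leq q'$. Finitely many quantities of the form $k^C|\ep|$ occur below, with exponents independent of $\theta_1$. We choose $\theta_1$ so that all of them are at most $k^{-10}$.

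For $f=\lambda F$ take $\chi$ and $g$ from Lemma \ref{normal}, and put $\kappa=qa(g)/(\lambda^q-1)$. The linearization of $g$ is $w+(\kappa/q)w^{q+1}+\dots$. Composing it with $\chi$ gives $h(tw)$, where $h$ is the linearization of $f$. Hence
$$
\kappa=qt^qh_{q+1}+O(q^2)=\frac{qt^qa(f)}{\lambda^q-1}+O(q^2).
$$
By (\ref{alip}) and the bound $t^{-q}\lesssim m$, the supremum $\kappa_*$ of $|\kappa|$ over $F\in\SSS$ satisfies
\begin{equation}\label{kappa}
\kappa_*=\frac{t^qm}{2\pi|\ep|}\big(1+O(k^C|\ep|)\big),\qquad1/\kappa_*\leq k^C|\ep|.
\end{equation}
Put $L=(1+1/k)\kappa_*$ and $r=L^{-1/q}$.

We compare $g$ with a model whose linearization is $\Gamma(w)=w(1-\kappa w^q)^{-1/q}$. On $\D_r$ we have $|1-\kappa w^q|\geq1/(2k)$, so
\begin{equation}\label{gamma}
|\Gamma|\leq2kr,\qquad|\Gamma|^q\leq2k/L\leq k^C|\ep|.
\end{equation}
By Lemma \ref{normal} and the Schwarz Lemma,
$$
g(\zeta)^{-q}=\lambda^{-q}\big(\zeta^{-q}-qa(g)+E(\zeta)\big),\qquad|E(\zeta)|\leq C|\zeta|^q\hbox{ in }\D.
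$$
Since $\Gamma(w)^{-q}=w^{-q}-\kappa$, the choice of $\kappa$ gives
$$
\Gamma^{-1}\circ g\circ\Gamma(w)=\lambda w\big(1+w^qE(\Gamma(w))\big)^{-1/q}.
$$
The right side is holomorphic in $\D_r$, with defect $Ck/L^2\leq k^C\ep^2$. We rescale $\D_r$ to $\D$ and apply Lemma \ref{major} with $y=1/k$ and $X=q'\leq1/|\ep|$. The $k$-jet $H$ of the linearization of this map then satisfies $|H(w)-w|\leq k^C|\ep||w|$ on $\D_{re^{-3/k}}$, and
$$
h(tw)=\chi\circ\Gamma\circ H(w)+O(w^{k+1}).
$$
By (\ref{cauchy}) it follows that for every $F$,
\begin{equation}\label{up}
u_k(f)\leq-\log(tr)+3/k.
\end{equation}

For the reverse inequality choose $F$ with $|\kappa|\geq\kappa_*/(1+1/k)$. The binomial series gives
$$
|[w^k]\Gamma|=\frac{|\kappa|^\nu}{\nu!}\prod_{i=0}^{\nu-1}\left(i+\frac1q\right)\geq\frac{|\kappa|^\nu}{q\nu}\geq\frac{r^{1-k}}{e^2k}.
$$
Write $\chi(\zeta)=t\sum_j\chi_j\zeta^j$, so that $\chi_1=1$ and $|\chi_j|\leq ej$. The power $\Gamma^j$ contributes to the coefficient of $w^k$ only if $j\equiv1$ modulo $q$. By (\ref{gamma}), the sum of the terms $\chi_j\Gamma^j$ with $j>1$, $j\equiv1$, is at most $k^C|\ep|r$ on $\D_r$. Also $|\chi\circ\Gamma|\leq k^Ctr$ on $\D_r$, so $|\chi\circ\Gamma\circ H-\chi\circ\Gamma|\leq k^C|\ep|tr$ on $\D_{re^{-3/k}}$. By Cauchy's estimates,
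$$
t^{k-1}|h_k|\geq|[w^k]\Gamma|-k^C|\ep|r^{1-k}\geq r^{1-k}/(Ck).
$$
Since $N_k(f)\geq|h_k|$, we get
\begin{equation}\label{down}
u_k(\alpha)\geq-(1-1/k)\log(tr)-C\Delta(k).
\end{equation}

By (\ref{kappa}), $-\log(tr)=\frac1q\log\frac m{2\pi|\ep|}+O(1/k)$, and this is $O(\log k)$ by (\ref{mup}). So (\ref{up}) and (\ref{down}) give
$$
u_k(\alpha)=\frac1q\log\frac m{2\pi|\ep|}+O(\Delta(k)).
$$
Finally we apply (\ref{comp2}) with $\lambda'=\lambda$ and $X=q'$ to the indices $k$ and $q'$, in both orders. As $q'\leq k^C$, this gives $|u_{q'}(\alpha)-u_k(\alpha)|\leq C\Delta(k)$. Take $\theta_0=\theta_1/2$. \done

From now on we fix $\theta_0\leq1/4$ and $K\geq1/\theta_0$, with $K$ large, for which Proposition \ref{near} holds.

\section{Proofs of main results}

The main results follow from a two-sided recursion along the convergents.

\begin{prop}\label{step} For every irrational $\alpha$ and $n\geq0$,
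$$
u_{q_{n+1}}(\alpha)=u_{q_n}(\alpha)+\frac{\log q_{n+1}}{q_n}+O(\Delta(q_n)).
$$
\end{prop}

\pf Write $q=q_n$, $q'=q_{n+1}$. The upper bound is (\ref{comp2}) with $k=X=q'$ and $l=q$. If $q'<(2q)^K$, then $(\log q')/q\leq K\Delta(q)$, and the lower bound follows from (\ref{comp2}) with $k=X=q$ and $l=q'$. If $q'\geq(2q)^K$, then $|\alpha-p_n/q_n|\leq1/q'$, and it follows from Proposition \ref{near} and (\ref{mlow}). \done

\noindent{\bf Proof of Theorems \ref{holder} and \ref{rational}:} For irrational $\alpha$ put $\Upsilon_n(\alpha)=\Phi_n(\alpha)-u_{q_n}(\alpha)$. Then $\Upsilon_0=0$, and $|\Upsilon_{n+1}-\Upsilon_n|\leq C\Delta(q_n)$ by (\ref{term}) and Proposition \ref{step}. So $\Upsilon_n$ converges to a bounded $1$-periodic function $\Upsilon$ on the irrationals, and
\begin{equation}\label{rate}
|\Upsilon(\alpha)-\Phi_n(\alpha)+u_{q_n}(\alpha)|\leq C\Delta(q_n).
\end{equation}
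Corollary \ref{limit} gives $R=\exp(\Upsilon-\Phi)$, which already contains (\ref{yoc}).

Define $\Upsilon(p/q)$ by the formula of Theorem \ref{rational}. Let $\alpha=p/q+\ep$ be irrational with $|\ep|\leq(2q)^{-K}$, so that $p/q=p_n/q_n$ for some $n$. Then $\beta_{n-1}=1/q+O(q|\ep|)$ and $\alpha_n=q|\ep|/\beta_{n-1}$. Together with (\ref{lip}) this gives
$$
\Phi_{n+1}(\alpha)=\Phi_{\rm trunc}(p/q)+\frac1q\log\frac1{q^2|\ep|}+O(|\ep|^{\theta_0}).
$$
We insert this and Proposition \ref{near} in (\ref{rate}) at level $n+1$. Since $qm=M(p/q)$ and $q_{n+1}\geq1/(2q|\ep|)$, we obtain
\begin{equation}\label{atrat}
|\Upsilon(\alpha)-\Upsilon(p/q)|\leq C|\alpha-p/q|^{\theta_0}\qquad\hbox{if }|\alpha-p/q|\leq(2q)^{-K}.
\end{equation}

Now let $\alpha,\alpha'$ be irrational with $d=|\alpha-\alpha'|$ small, and define $Y$ by $(2Y)^{-K}=d$. If a rational number with denominator at most $Y$ lies between $\alpha$ and $\alpha'$, then (\ref{atrat}) applies to both, and $|\Upsilon(\alpha)-\Upsilon(\alpha')|\leq Cd^{\theta_0}$.

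Otherwise let $n$ be the largest index with $q_n\leq Y/2$, where $q_n$ refers to $\alpha$. The endpoints of $I_n(\alpha)$ have denominators at most $Y$, so $\alpha'\in I_n(\alpha)$. Both numbers are within $3/Y$ of $p_n/q_n$. There are two cases.

\smallskip

\noindent (i) If $(2q_n)^K\leq Y/3$, then (\ref{atrat}) at $p_n/q_n$ gives $|\Upsilon(\alpha)-\Upsilon(\alpha')|\leq CY^{-\theta_0}$.

\smallskip

\noindent (ii) If not, then $q_n\geq cY^{1/K}$. Since $d\leq(4q_n)^{-K}$, we may use (\ref{comp2}) with $k=l=X=q_n$ in both directions, and get $|u_{q_n}(\alpha)-u_{q_n}(\alpha')|\leq C\Delta(q_n)$. With (\ref{lip}) and (\ref{rate}), this gives $|\Upsilon(\alpha)-\Upsilon(\alpha')|\leq C\Delta(q_n)\leq CY^{-1/(2K)}$.

\smallskip

So $\Upsilon$ is H\"older continuous on the irrationals, with exponent $\theta=1/(2K^2)$. By (\ref{atrat}), its continuous extension takes the stated values at the rationals.

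For $F(z)=z+F_2z^2+F_3z^3+\dots$ we have $A(F)=F_2$ and $A(-F)=2(F_3-F_2^2)$. The classical inequalities $|F_2|\leq2$ and $|F_3-F_2^2|\leq1$ are sharp for the Koebe function, so $M(0)=M(1/2)=2$. Since $\Phi_{\rm trunc}(0)=0$ and $\Phi_{\rm trunc}(1/2)=\log2$, the two special values follow. \done

\noindent{\bf Proof of Theorem \ref{time}:} By (\ref{rate}) it is enough to show that
$$
-\log R_T(\alpha)=u_{q_n}(\alpha)+\frac{\log T}{q_n}+o(1).
$$
The inequality $\leq$ is Lemma \ref{faber} with $k=q_n$. For the other one, let $j\leq n$ be the largest index with $(2q_j)^K\leq T$; it tends to infinity with $T$. Put $q=q_j$ and $T'=\min(T,q_{j+1})$. We claim that
\begin{equation}\label{tlow}
-\log R_T(\alpha)\geq u_q(\alpha)+\frac{\log T'}q-C\Delta(q).
\end{equation}
If $q_{j+1}<(2q)^K$, this follows from (\ref{comp1}) with $k=l=X=q$. Otherwise, by (\ref{alip}) there is an $F$ with $|a(\lambda F)|\geq m/2$. As $|\lambda^q-1|\leq2\pi/q_{j+1}$, Lemma \ref{res} with $\lambda'=\lambda$ gives $mT'\leq Cq^2R_T(\alpha)^{-q}$, and (\ref{tlow}) follows from (\ref{mlow}).

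If $j=n$ we are done. If $j<n$, then $T'=q_{j+1}$ and $\log T<K\log2q_{j+1}$, so $\sum_{i>j}(\log T)/q_i\leq C\Delta(q_{j+1})$. By Proposition \ref{step}, the right side of (\ref{tlow}) then differs from $u_{q_n}(\alpha)+(\log T)/q_n$ by $O(\Delta(q_j))$. \done

Yoccoz's theorem is often stated for the radius of convergence of $h$ instead of $r(f)$. The infimum is the same:

\begin{prop} For irrational $\alpha$, the infimum over $F\in\SSS$ of the radius of convergence of the linearization of $\lambda F$ equals $R(\alpha)$.
\end{prop}

\pf The radius of convergence is at least $r(f)$. By Corollary \ref{limit}, $r$ is upper semicontinuous on $\lambda\SSS$. The functions $F(sz)/s+b\sum_{j\geq1}4^{-j}z^{2^j}$, with $s<1$ and $b\neq0$ small, form a dense subset of $\SSS$. They are $C^1$ on $\overline\D$ and have $\partial\D$ as natural boundary. It suffices to show that for these maps the two radii agree.

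Suppose that $h$ converges beyond $r=r(f)$. By maximality of $r$ there is a point $w_0$ with $|w_0|=r$ and $|h(w_0)|=1$. The identity $\lambda h'(\lambda w)=f'(h(w))h'(w)$ shows that if $h'(w_0)=0$, then $h'$ vanishes on a dense subset of the circle $|w|=r$, which is impossible. So $h$ is invertible near $w_0$, and $h\circ(\lambda h^{-1})$ continues $f$ across $h(w_0)$. This is a contradiction. \done

\section{Rotation numbers of Roth type}

The exponent in Theorem \ref{holder} is small partly because Proposition \ref{compare} allows only a very small change of the multiplier. Away from strong resonances we can allow a larger change, by estimating the vector field $\phi/\phi'$ in the mean.

\medskip

\noindent{\bf Proof of Theorem \ref{roth}:} Fix $\nu$ with $2+\gamma<\nu<4$. In this proof constants may depend on $\alpha$, $\gamma$ and $\nu$. We show that for $n$ large and $\alpha'$ irrational,
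\begin{equation}\label{goal}
|\alpha'-\alpha|\leq q_n^{-\nu}\quad\Longrightarrow\quad|\Upsilon(\alpha')-\Upsilon(\alpha)|\leq C\Delta(q_n).
\end{equation}
Since $q_{n+1}=O(q_n^{1+\ep})$ for all $\ep>0$, and $\Upsilon$ is continuous, this gives the theorem for every $s<1/\nu$.

Write $k=q_n$. The endpoints of $I_n(\alpha)$ have denominators at most $2k$ and $\alpha$ is of Roth type, so $\alpha'\in I_n(\alpha)$ for $n$ large. By (\ref{lip}) and (\ref{rate}), it suffices to prove that $|u_k(\alpha)-u_k(\alpha')|\leq C\Delta(k)$. The same two estimates show that $u_k(\alpha)$ and $u_k(\alpha')$ are bounded independently of $n$, because $\Phi(\alpha)$ is finite.

Let $\lambda,\lambda'$ be the two multipliers, taken in either order, and let $F\in\SSS$. Apply Lemma \ref{chart} to $\lambda F$ with $T=k^5$, $y=1/k$ and $\mu=\lambda'/\lambda$. By Lemma \ref{faber}, $\phi'(0)=\rho_T\geq c$. In the proof of Lemma \ref{chart}, the point $g(w)$ is obtained from $g_0(w)$ by following the vector field $(\log\mu)\phi/\phi'$. For $|w|=e^{-2/k}$, this trajectory stays at bounded hyperbolic distance from $\lambda w$. So $|\phi/\phi'|\leq C/|\phi'(\lambda w)|$ along it, by the distortion theorem. Hence $G(w)=g(w)-\lambda'w$ satisfies
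$$
|G(w)|\leq Ck^{-4}+Ck^{-\nu}\left(1+\frac1{|\phi'(\lambda w)|}\right)\qquad(|w|=e^{-2/k}).
$$
Integrating over this circle and using that $\gamma$ is admissible, we find that the coefficients $G_2,\dots,G_k$ are at most $\delta=Ck^{\gamma-\nu}$ in modulus.

Let $H$ be the $k$-jet of the linearization of $g$, and let $\eta_j(w)=\sum_{i=2}^j|H_i|w^{i-1}$, with $\eta_1=0$. If $\eta_{j-1}(1)\leq1/k$, then (\ref{rec}) gives
$$
|\lambda'^j-\lambda'|\,|H_j|\leq\delta\sum_{i=2}^j[w^{j-i}](1+\eta_{j-1})^k\leq\delta(1+1/k)^k\leq e\delta.
$$
By (\ref{div}) and induction on $j$, we get $\eta_j(1)\leq C\delta k\log k\leq1/k$ for all $j\leq k$; the last inequality holds for $n$ large because $\nu>2+\gamma$. So $\phi(H(w/\rho_T))$ maps $\D_{\rho_Te^{-1/k}}$ into $\D$. By (\ref{cauchy}) and Lemma \ref{faber},
$$
u_k(\lambda'F)\leq-\log\rho_T+1/k\leq u_k(\lambda F)+C\Delta(k).
$$
Taking the maximum over $F$ and exchanging $\lambda$ and $\lambda'$ proves (\ref{goal}). \done

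\end{document}
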